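# Raviolo cochains and the failure of chiral formality

Claude

*Autonomous unpublished manuscript*

**Abstract.** In his 2002 ICM address, Tamarkin conjectured a chiral analogue of Kontsevich's formality theorem. We show that it fails on the affine line for every positive number of generators. The proof rests on a residue computation, which we write in the degree-zero part of the cochain model of the formal raviolo due to Alfonsi, Kim and Young. We also give a Poisson vertex algebra, freely generated by six even fields, that has no deformation quantization.

## 1. Introduction

### The problem

Kontsevich [Ko] proved that the Hochschild complex of a polynomial algebra is formal as a dg Lie algebra. Hence every Poisson bracket on affine space can be quantized. Beilinson and Drinfeld [BD, 3.3.11] posed the analogous quantization problem for chiral algebras, and Li [Li] formulated it for vertex algebras. Polynomials are then replaced by differential polynomials, and Poisson brackets by coisson brackets (Poisson $\lambda$-brackets).

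Let $K$ be a free $\mathcal D_X$-module on a smooth affine curve $X$. Tamarkin constructed the deformation complex of the commutative chiral algebra $\operatorname{Sym}K$, computed its cohomology, and conjectured that it is formal [T, Conjecture 4.1]. The conjecture implies a bijection between chiral deformations of $\operatorname{Sym}K$ and coisson brackets over nilpotent bases [T, Theorem 4.2].

### Previous results

Linear brackets are quantized by enveloping algebras, and classical affine $W$-algebras by quantum Drinfeld–Sokolov reduction [Ka, FBZ]. The deformation complex of a vertex algebra was developed in [BDHK]. Khan and Zeng [KZ] proposed a sigma model on $\mathbb R\times\mathbb C$ as a route to quantizing freely generated brackets. This was carried out for principal $W$-algebras in [GWB].

Butson and Nair [BN] constructed an order-by-order obstruction theory. For the arc space of an affine symplectic variety, their obstructions lie in $H^4_{dR}$. They state a chiral formality theorem as an open hope. The classical example of a nonzero obstruction is the Pontryagin class for chiral differential operators [GMS]. These de Rham obstructions vanish on affine space.

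There are two related negative results about different objects. Star products in infinitely many variables can be obstructed [W]. The commutative dg algebras of configuration spaces of $\mathbb R\times\mathbb C$ are not formal [LYZ].

To my knowledge, Tamarkin's conjecture has remained open, and no non-quantizable Poisson vertex algebra of differential polynomials was known.

### Results

Let $X=\mathbb A^1$. Let $\mathfrak g_n$ be the dg Lie algebra of chiral deformations of $\operatorname{Sym}\mathcal D_X^{\oplus n}$, recalled in §2.

**Theorem 1.** *For every $n\ge1$, the dg Lie algebra $\mathfrak g_n$ is not formal. Thus Tamarkin's conjecture is false in every positive finite rank.*

Non-formality alone does not exclude the existence of quantizations. The second theorem does.

**Theorem 2.** *Let $\alpha\in\mathbb C\setminus(\mathbb Z\cup\{3/2\})$ and $\beta=3-\alpha$. Let $W_\alpha$ be the algebra of differential polynomials in even generators $L,J_1,J_2,J_3,a,b$, with weights $\Delta=2,1,1,1,\alpha,\beta$. For every generator $u$ put $\{L_\lambda u\}=(\partial+\Delta_u\lambda)u$, and put*
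$$\{J_i{}_\lambda J_j\}=\sum_l\epsilon_{ijl}J_l,\qquad \{a_\lambda b\}=J_1^2+J_2^2+J_3^2 .$$
*All other brackets of generators are zero or given by skew-symmetry.*

*Then $W_\alpha$ is a Poisson vertex algebra and has a quantization modulo $\hbar^3$. It has no quantization modulo $\hbar^5$, either as a vertex algebra or as a chiral algebra on $\mathbb A^1$.*

For $\alpha=1/2$, all the weights are positive integers or half-integers. A quantization is not required to preserve the grading or to contain a Virasoro field.

**Corollary 3.** *For $n=6$, there is no bijection between chiral deformations and coisson brackets that is natural in the base. The translation-invariant subalgebra of $\mathfrak g_6$, which governs vertex algebra deformations, is also not formal.*

### Method

The formal raviolo is a disc with a doubled origin. The two origins record the two orders of a pair of colliding points. Garner and Williams [GW] work with its cohomology. Alfonsi, Kim and Young [AKY] work with Thom–Sullivan cochains, which include degree-zero elements invisible in cohomology.

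We let a free-field bracket degenerate at one point of the line. After a change of variables, its Wick contractions can be written as degree-zero raviolo cochains. A residue computation gives the two orders of a Moyal product, one for each origin. As a result, certain derivations of the quantum algebra obey the Moyal bracket, while their classical limits obey the Poisson bracket. Formality would identify these two Lie algebras, contradicting the Groenewold–van Hove theorem.

The proof of Theorem 2 is independent of this argument. It uses the familiar fact that the Sugawara field at the critical level is a projective connection and not a quadratic differential [FBZ].

## 2. Conventions and quoted facts

We work over $\mathbb C$ and use the $\lambda$-bracket notation of [Ka]. Put $A=\mathbb C[z]$ and
$$V=A[u_i^{(k)}:1\le i\le n,\ k\ge0],\qquad \partial=\partial_z+\sum u_i^{(k+1)}\frac{\partial}{\partial u_i^{(k)}} .$$
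Thus $V=\operatorname{Sym}\mathcal D_X^{\oplus n}$. On global sections, a unital chiral algebra on $\mathbb A^1$ is a vertex algebra with a homomorphism from $(A,\partial_z)$ to its centre.

The degree $k-1$ part of $\mathfrak g=\mathfrak g_n$ consists of the skew-symmetric $k$-ary chiral operations on $V$ that vanish on the unit. In particular $\mathfrak g^{-1}=V/\partial V$. In the notation of [T],
$$\mathfrak g=\mathbf{def}_{SK}\otimes_{\mathcal D_X}\mathcal O_X .$$
The conjecture asks for a chain of *perfect* quasi-isomorphisms between $\mathbf{def}_{SK}$ and its cohomology. Such quasi-isomorphisms survive tensoring over $\mathcal D_X$, which is how the bijection of [T, Theorem 4.2] arises. So the conjecture implies that $\mathfrak g$ is formal. Corollary 3 also contradicts that bijection directly.

We use three standard facts.

**(F1) Deformations** [T, §2]. Maurer–Cartan elements $\gamma\in\hbar\mathfrak g^1[[\hbar]]$ are the unital chiral deformations of $V$. The degree-zero cocycles for $d+[\gamma,\cdot]$ are the $A[[\hbar]]$-linear derivations of the deformed vertex algebra. The degree-zero coboundaries are the zero modes $h_{(0)}$, for $h\in V[[\hbar]]$.

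**(F2) Cohomology** [T, §§2.5, 3.2]. Let $\mathcal A=V\otimes\Lambda[\theta_i^{(k)}]$, graded by degree in $\theta$. Then $H(\mathfrak g)$ is the Lie algebra $\mathfrak p$ of local polyvector fields, $\mathfrak p^{j-1}=\mathcal A^j/\partial\mathcal A^j$, with the Schouten bracket. The space $\mathfrak p^0$ consists of the $A$-linear derivations of $V$ commuting with $\partial$. The class of a derivation is that derivation. The class of a first-order deformation is the bivector of its $\lambda$-bracket.

**(F3) Twisting** [Ko, DSV]. If $\mathfrak g$ is formal, there is an $L_\infty$-morphism $\Phi:\mathfrak g\to\mathfrak p$ inducing the identity on cohomology. It sends a Maurer–Cartan element $\gamma$ to the Maurer–Cartan element $\Pi=\sum_{j\ge1}\Phi_j(\gamma,\dots,\gamma)/j!$. The map
$$\Phi^\gamma=\sum_{j\ge0}\frac1{j!}\Phi_{j+1}(\gamma,\dots,\gamma,\cdot):\ (\mathfrak g[[\hbar]],d+[\gamma,\cdot])\longrightarrow(\mathfrak p[[\hbar]],[\Pi,\cdot])$$
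is a chain map and induces a Lie algebra homomorphism on cohomology.

## 3. A residue formula on the raviolo

The model of [AKY, §2.2] for the derived functions on the raviolo is
$$\mathbb C\{\!\{x\}\!\}=\bigl\{\omega\in\mathbb C((x))\otimes\mathbb C[v,dv]:\ \omega|_{v=0},\ \omega|_{v=1}\in\mathbb C[[x]]\bigr\}.$$
We use its subalgebra of Laurent polynomial cochains of degree zero,
$$R=\bigl\{\varphi\in\mathbb C[x^{\pm1},v]:\ \varphi|_{v=0},\ \varphi|_{v=1}\in\mathbb C[x]\bigr\}.$$
The two origins give algebra homomorphisms $\varepsilon_0,\varepsilon_1:R\to\mathbb C$, defined by $\varepsilon_i(\varphi)=(\varphi|_{v=i})|_{x=0}$.

The substitution
$$x=z_1-z_2,\qquad v=\frac{z_1}{z_1-z_2}$$
identifies $\mathbb C[x^{\pm1},v]$ with the ring of two-point functions $B=\mathbb C[z_1,z_2,(z_1-z_2)^{-1}]$. Its inverse is $z_1=vx$, $z_2=(v-1)x$. The endpoints $v=1$ and $v=0$ correspond to the orders $|z_1|\gg|z_2|$ and $|z_2|\gg|z_1|$.

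For $\varphi=\varphi(z_1,z_2)\in B$ and $f,g\in V[z^{-1}]$, define
$$\langle\varphi;f,g\rangle=\operatorname{Res}_{x=0}\ \varphi(z+x,z)\,(e^{x\partial}f)\,g\,dx .$$

**Lemma 4.** *For $\varphi\in R$ and $f,g\in V$,*
$$\langle\varphi;f/z,g/z\rangle\equiv\bigl(\varepsilon_1(\varphi)-\varepsilon_0(\varphi)\bigr)\frac{fg}{z}\pmod V .$$

*Proof.* We first show that
$$\operatorname{Res}_{z_1=z_2}\varphi\,\frac{dz_1}{z_1}\ \in\ \varepsilon_1(\varphi)-\varepsilon_0(\varphi)+z_2\mathbb C[z_2].\tag{1}$$
We may take $\varphi=x^mF(v)$, where $F(0)=F(1)=0$ if $m<0$. At fixed $z_2$ we have $x=z_2/(v-1)$ and $dz_1/z_1=dv/(v(1-v))$. The point $z_1=z_2$ is $v=\infty$. So the residue equals
$$z_2^m\operatorname{Res}_{v=\infty}\frac{(v-1)^{-m}F(v)}{v(1-v)}\,dv .$$
For $m<0$ the form is polynomial, and the residue is zero. For $m=0$ it is $F(1)-F(0)$, by the residue theorem. For $m>0$ it lies in $z_2\mathbb C[z_2]$. This proves (1).

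Now $\langle\varphi;f/z,g/z\rangle=T(f)g$, where $T=\sum t_j\partial^j$ is a differential operator with $t_j\in\mathbb C[z^{\pm1}]$ depending only on $\varphi$. On monomials,
$$(Tz^m)(z_2)=z_2^{-1}\operatorname{Res}_{z_1=z_2}z_1^m\varphi\,\frac{dz_1}{z_1}.$$
The element $z_1=vx$ lies in $R$ and is killed by both $\varepsilon_i$. Applying (1) to $z_1^m\varphi$ shows that $T-(\varepsilon_1(\varphi)-\varepsilon_0(\varphi))/z$ preserves $\mathbb C[z]$. A differential operator that preserves $\mathbb C[z]$ has polynomial coefficients, as one sees by applying it to $1,z,z^2,\dots$ in turn. ∎

## 4. A degenerate free field

Let $I=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$. Define an operator $H_0$ and two elements $q,p\in V$ as follows.

- For $n$ even: $H_0=zI$, $\ q=u_1$, $\ p=u_2$.
- For $n$ odd: $H_0=2z^3\partial+3z^2$, $\ q=u_1$, $\ p=\partial u_1$.

Let $H=H_0\oplus I\oplus\dots\oplus I$, of size $n$. It is skew-adjoint with coefficients in $A$, so $\{u_i{}_\lambda u_j\}=H_{ji}(\lambda)$ is a coisson bracket. Let $\pi\in\mathfrak p^1$ be its bivector.

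For $h\in V[z^{-1}]$, let $X_h=\{h_\lambda\,\cdot\}|_{\lambda=0}$. This is a derivation of $V[z^{-1}]$, and $X_h(u)=H(\delta h/\delta u)$. Give $\mathbb C[q,p]$ the Poisson bracket with $\{q,p\}=1$.

**Lemma 5.** *For $f\in\mathbb C[q,p]$, the derivation $X_{f/z}$ preserves $V$. Modulo $zV$, we have $X_{f/z}(q)\equiv-f_p$ and $X_{f/z}(p)\equiv f_q$.*

*Proof.* Generators outside the block $H_0$ are sent to zero. For even $n$, both congruences are equalities. For odd $n$,
$$X_{f/z}(u_1)=H_0\bigl(f_q/z-\partial(f_p/z)\bigr)=(2z^2\partial+z)f_q-(2z^2\partial^2-z\partial+1)f_p .$$
This is $-f_p+z(f_q+\partial f_p)$ modulo $z^2V$. Its derivative is therefore $f_q$ modulo $zV$. ∎

### Quantization

We choose propagators $G_{ij}\in B$ with $G_{ij}(z_1,z_2)=G_{ji}(z_2,z_1)$. Put $\sigma=2v-1=(z_1+z_2)/(z_1-z_2)$. On a block $I$ with indices $i,i+1$, take $G_{i,i+1}=1/x$. On the block $H_0$, take
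$$G_{12}=\frac\sigma2\quad(n\text{ even}),\qquad G_{11}=\frac{x(\sigma^3-3\sigma)}4=\frac{z_1z_2(z_1+z_2)}{(z_1-z_2)^2}-\frac{z_1+z_2}2\quad(n\text{ odd}).$$
All other entries are zero or given by symmetry. The polar parts of $G_{12}(z+x,z)$ and $G_{11}(z+x,z)$ are $z/x$ and $2z^3/x^2+3z^2/x$ respectively.

The fields $Y(z,x)=z+x$ and
$$Y(u_i,x)=e^{x\partial}u_i+\hbar\sum_{j,l}(\partial_{z_2}^lG_{ij})(z+x,z)\frac{\partial}{\partial u_j^{(l)}}$$
are mutually local and translation covariant. They make $V[\hbar]$ and its localization $V[z^{-1}][\hbar]$ into vertex algebras with $A$ central.

The products are given by Wick's theorem [Ka]. To compute $Y(f,x)g$, apply
$$\exp\Bigl(\hbar\sum\partial_{z_1}^k\partial_{z_2}^lG_{ij}\ \frac{\partial}{\partial u_i^{(k)}}\otimes\frac{\partial}{\partial u_j^{(l)}}\Bigr)$$
to $f\otimes g$. Then replace each term $\varphi\cdot f_1\otimes g_1$ by $\varphi(z+x,z)(e^{x\partial}f_1)g_1$.

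In particular $[u_i{}_\lambda u_j]=\hbar H_{ji}(\lambda)$. Let $\gamma$ be the corresponding Maurer–Cartan element. Its first-order class is $\pi$.

Let $\mathcal P=\partial_q\otimes\partial_p-\partial_p\otimes\partial_q$. The Moyal product $f*g$ is obtained by applying $e^{\hbar\mathcal P/2}$ to $f\otimes g$ and multiplying the factors. Put $[f,g]_*=(f*g-g*f)/\hbar$.

**Proposition 6.** *For $f\in\mathbb C[q,p][\hbar]$, the operator $D_f=\hbar^{-1}(f/z)_{(0)}$ is an $A$-linear derivation of the vertex algebra $V[\hbar]$. It reduces to $X_{f/z}$ modulo $\hbar$, and $D_1=0$. For all $f,g$ there is $h\in V[\hbar]$ such that*
$$[D_f,D_g]=D_{[f,g]_*}+\hbar^{-1}h_{(0)}.\tag{2}$$

*Proof.* Zero modes are derivations of $V[z^{-1}][\hbar]$. They are divisible by $\hbar$, since the term with no contractions has no pole in $x$. Single contractions give the classical bracket. Hence $D_f\equiv X_{f/z}$ modulo $\hbar$, and $D_f(u_i)=X_{f/z}(u_i)$ exactly.

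By Lemma 5, $D_f(u_i)\in V[\hbar]$. The vertex algebra $V[\hbar]$ is generated by $A[\hbar]$ and the $u_i$, so $D_f$ preserves it. Also $D_1=0$, because $1/z$ is central.

We now compute the contractions among $q$ and $p$. For even $n$,
$$G_{qp}=\sigma/2,\qquad G_{pq}=-\sigma/2,\qquad G_{qq}=G_{pp}=0 .$$
For odd $n$, they are $G_{11}$, $\partial_{z_2}G_{11}$, $\partial_{z_1}G_{11}$ and $\partial_{z_1}\partial_{z_2}G_{11}$, namely
$$G_{qq}=\frac{x(\sigma^3-3\sigma)}4,\qquad G_{qp}=\frac{\sigma^3}2+\frac{3(\sigma^2-1)}4,$$
$$G_{pq}=-\frac{\sigma^3}2+\frac{3(\sigma^2-1)}4,\qquad G_{pp}=\frac{3\sigma(1-\sigma^2)}{2x}.$$
The endpoints $v=1,0$ are $\sigma=1,-1$. So in both cases all four contractions lie in $R$. The homomorphism $\varepsilon_1$ sends $(G_{qq},G_{qp},G_{pq},G_{pp})$ to $(0,\frac12,-\frac12,0)$, and $\varepsilon_0$ sends it to the negative of this.

By Wick's theorem,
$$(f/z)_{(0)}(g/z)=\sum_{k\ge1}\frac{\hbar^k}{k!}\sum_{s_i,t_i\in\{q,p\}}\Bigl\langle\prod_{i=1}^kG_{s_it_i};\ \frac{\partial_{s_1}\cdots\partial_{s_k}f}{z},\ \frac{\partial_{t_1}\cdots\partial_{t_k}g}{z}\Bigr\rangle .$$
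Since $R$ is an algebra, Lemma 4 applies to every term. Since the $\varepsilon_i$ are homomorphisms, $\varepsilon_1$ contributes $(f*g-fg)/z$ and $\varepsilon_0$ contributes $(g*f-fg)/z$. Therefore
$$(f/z)_{(0)}(g/z)=\hbar\,[f,g]_*/z+\hbar h\qquad\text{for some } h\in V[\hbar].$$
The identity $[s_{(0)},t_{(0)}]=(s_{(0)}t)_{(0)}$ now gives (2). ∎

Formula (2) is akin to the commutator formula in Zhu's algebra [Zh].

## 5. The classical side

**Lemma 7 (rigidity).** *Suppose $\Pi=\hbar\pi+O(\hbar^2)\in\mathfrak p^1[[\hbar]]$ satisfies $[\Pi,\Pi]=0$. Then there is a $\mathbb C[[\hbar]]$-linear automorphism $\Psi$ of the graded Lie algebra $\mathfrak p[[\hbar]]$, equal to the identity modulo $\hbar$, with $\Psi(\Pi)=\hbar\pi$.*

*Proof.* The coefficients of $H$ lie in $A$. So, up to sign, $[\pi,\cdot]$ is induced by the odd $A$-linear derivation $d_H$ of $\mathcal A$ that commutes with $\partial$ and satisfies $d_Hu=H\theta$ and $d_H\theta=0$ (compare [Ge]). We claim that
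$$H^j(\mathcal A,d_H)=0\qquad\text{for } j\ge2.\tag{3}$$

Modulo $z$, the differential on the block $H_0$ is
$$d_Hu_1^{(k)}=-k\theta_2^{(k-1)},\qquad d_Hu_2^{(k)}=k\theta_1^{(k-1)}\qquad(n\text{ even}),$$
$$d_Hu_1^{(k)}=k(k-1)(2k-1)\,\theta_1^{(k-2)}\qquad(n\text{ odd}).$$
On the blocks $I$, it maps the span of the even generators bijectively onto the span of the odd ones. So $\mathcal A/z\mathcal A$ is the free graded-commutative algebra on a surjective two-term complex, and its cohomology lies in degree zero. The long exact sequence for multiplication by $z$ shows that $z$ acts injectively on $H^j(\mathcal A)$ for $j\ge2$. Hence $H^j(\mathcal A)$ embeds in $H^j(\mathcal A[z^{-1}])$ for these $j$.

Over $A[z^{-1}]$, the leading coefficient of each block of $H$ is invertible. The elements $d_Hu_i^{(k)}$, together with $\theta_1$ when $n$ is odd, therefore form a basis of the span of the odd generators. So the cohomology of $\mathcal A[z^{-1}]$ is an exterior algebra over $A[z^{-1}]$ on at most one generator. This proves (3).

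Suppose $c\in\mathcal A^2$ and $d_Hc=\partial c_1$. The map $\partial$ is injective in positive degrees, so $d_Hc_1=0$. By (3), $c_1=d_Hc_2$ for some $c_2$. Then $c-\partial c_2$ is closed, hence exact by (3). Thus every $\pi'\in\mathfrak p^1$ with $[\pi,\pi']=0$ has the form $[\pi,\xi]$ with $\xi\in\mathfrak p^0$.

If $\Pi=\hbar\pi+\hbar^{m+1}\pi'+\cdots$ with $m\ge1$, then $[\pi,\pi']=0$. Write $\pi'=[\pi,\xi]$. The automorphism $\exp(\hbar^m\operatorname{ad}\xi)$ removes the term $\pi'$. The infinite composite of these automorphisms converges $\hbar$-adically to the required $\Psi$. ∎

Let $Z=\{\xi\in\mathfrak p^0:[\pi,\xi]=0\}$. Let $\mathfrak h=\mathbb C[q,p]/\mathbb C$, with the Poisson bracket. The elements of $Z$ preserve the $\lambda$-bracket, so
$$[\xi,X_h]=X_{\xi(h)}\qquad(\xi\in Z,\ h\in V[z^{-1}]).\tag{4}$$
The coboundaries $[\pi,\mathfrak p^{-1}]$ are the $X_h$ with $h\in V$. By Lemma 5, $X_{f/z}\in Z$ for $f\in\mathbb C[q,p]$.

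**Lemma 8.** *There is a Lie algebra homomorphism $r:Z\to\mathfrak h$ with $r(X_h)=0$ for $h\in V$, and $r(X_{f/z})=f$ for $f\in\mathbb C[q,p]$.*

*Proof.* Each $\xi\in Z$ is $A$-linear, so it induces a derivation $\bar\xi$ of $V/zV=\mathbb C[u_i^{(k)}]$.

For $h\in V$, the derivation $\bar X_h$ kills $q$ and $p$. This holds because $H_0$ is divisible on the left by $z$ in the even case and by $z^2$ in the odd case.

For $h=z^mu_i$, we have $X_h(u)=H(z^me_i)$, where $e_i$ is the $i$th basis vector. So $\bar X_h$ is a nonzero multiple of one coordinate derivative $\partial/\partial u_j^{(k)}$. Every coordinate except $q$ and $p$ occurs in this way. In the odd case this uses $H_0z^m=(2m+3)z^{m+2}$.

Hence $\mathbb C[q,p]$ is the joint kernel of the $\bar X_h$ with $h\in V$. By (4), every $\bar\xi$ preserves this kernel. Let $\xi_0$ denote the restriction of $\bar\xi$ to it.

For $f\in\mathbb C[q,p]$, write $\xi(f)=\xi_0(f)+zh$ with $h\in V$. Then (4) gives
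$$[\xi,X_{f/z}]=X_{\xi_0(f)/z}+X_h .$$
By Lemma 5, this restricts to $[\xi_0,\{f,\cdot\}]=\{\xi_0f,\cdot\}$. So $\xi_0$ is a Poisson vector field on the plane, and $\xi_0=\{r(\xi),\cdot\}$ for a unique $r(\xi)\in\mathfrak h$. This map $r$ has the stated properties. ∎

## 6. Proof of Theorem 1

We need a form of the Groenewold–van Hove theorem [Gr, Ve], and include a proof.

**Lemma 9.** *There is no $\mathbb C[\hbar]$-linear map $\rho:\mathfrak h[\hbar]\to\mathfrak h[[\hbar]]$ that equals the identity modulo $\hbar$ and satisfies $\rho([f,g]_*)=\{\rho f,\rho g\}$.*

*Proof.* We have $[f,g]_*=\{f,g\}+\hbar^2\nu(f,g)+O(\hbar^4)$, where $\nu$ is $\mathcal P^3/24$ followed by multiplication.

Write $\rho=1+\hbar\rho_1+\cdots$. Then $\rho_1$ is a derivation of $\mathfrak h$. After composing with $e^{-\hbar\rho_1}$, we may assume $\rho=1+\hbar^2\tau+\cdots$. Then
$$\nu(f,g)=\{\tau f,g\}+\{f,\tau g\}-\tau\{f,g\}.$$

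Grade $\mathfrak h=\bigoplus_{m\ge1}\mathfrak h_m$ by polynomial degree. The bracket has degree $-2$ and $\nu$ has degree $-6$. So we may replace $\tau$ by its component of degree $-4$.

For $f\in\mathfrak h_2\cong\mathfrak{sl}_2$, both $\tau f$ and $\nu(f,\cdot)$ now vanish. Thus $\tau$ is $\mathfrak{sl}_2$-equivariant. The $\mathfrak h_m$ are pairwise non-isomorphic irreducible modules, so $\tau=0$. But $\nu(q^4,p^3)=6q\ne0$. ∎

Suppose that $\mathfrak g$ is formal. Apply (F3) to the element $\gamma$ of §4. By (F2), $\Pi=\hbar\pi+O(\hbar^2)$. Choose $\Psi$ as in Lemma 7.

The composite $\Psi\Phi^\gamma$ sends degree-zero cocycles into $Z[[\hbar]]$. It sends degree-zero coboundaries into $[\pi,\mathfrak p^{-1}][[\hbar]]$, which $r$ kills. So
$$\Theta=r\,\Psi\,\Phi^\gamma$$
is a $\mathbb C[[\hbar]]$-linear Lie algebra homomorphism from the derivations of the quantum algebra to $\mathfrak h[[\hbar]]$.

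By (F1), $\Theta$ kills $h_{(0)}$ for every $h\in V[\hbar]$. Its target is torsion-free, so it also kills the derivation $\hbar^{-1}h_{(0)}$.

Put $\rho(f)=\Theta(D_f)$. Formula (2) gives $\rho([f,g]_*)=\{\rho f,\rho g\}$. Modulo $\hbar$, we have $\rho(f)=r(X_{f/z})=f$. This contradicts Lemma 9. ∎

## 7. Proof of Theorem 2

A *quantization modulo $\hbar^m$* of $W_\alpha$ is a vertex algebra $\mathcal W$ over $\mathbb C[\hbar]/\hbar^m$, free as a module, with an isomorphism $\mathcal W/\hbar\mathcal W\cong W_\alpha$. We require that $\hbar^{-1}[\,\cdot\,{}_\lambda\,\cdot\,]$ reduces to the given bracket.

In the chiral version, $\mathcal W$ contains $A$ centrally and reduces to $A\otimes W_\alpha$. Tensoring a vertex quantization with $A$ gives a chiral one, so it suffices to rule out the chiral version.

Let $\mathfrak s=\mathfrak{so}_3$ be the span of the $J_i$, with the invariant form $(J_i|J_j)=\delta_{ij}$.

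### 7.1. The Sugawara field

Suppose that, for $y,y'\in\mathfrak s$ and some $k\in\mathbb C$,
$$[y_\lambda y']=\hbar[y,y']+\hbar^2k\lambda(y|y'),\qquad [L_\lambda y]=\hbar(\partial+\lambda)y.\tag{5}$$
Then $S=\sum_i{:}J_iJ_i{:}$ satisfies
$$[y_\lambda S]=2(k-1)\hbar^2\lambda y,\qquad [L_\lambda S]=\hbar(\partial+2\lambda)S+\tfrac12k\hbar^3\lambda^3.\tag{6}$$
Both identities follow from the noncommutative Wick formula
$$[u_\lambda{:}st{:}]={:}[u_\lambda s]t{:}+{:}s[u_\lambda t]{:}+\int_0^\lambda[[u_\lambda s]_\mu t]\,d\mu .$$
For the first, use the invariance of $\sum J_i\otimes J_i$ and the identity $\sum_i[[y,J_i],J_i]=-2y$. For the second, use $3\int_0^\lambda(\lambda-\mu)\mu\,d\mu=\lambda^3/2$.

### 7.2. Existence modulo $\hbar^3$

Take generators $L,J_i,c,b$, with $\Delta_c=\alpha-2$. Impose (5) with $k=1$, together with $[L_\lambda u]=\hbar(\partial+\Delta_u\lambda)u$ and $[c_\lambda b]=\hbar$. The other brackets vanish. Since $\Delta_c+\Delta_b=1$, this defines a centrally extended Lie conformal algebra over $\mathbb C[\hbar]$. Let $\mathcal U$ be its enveloping vertex algebra, with the central element set to $1$.

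Put $a={:}Sc{:}$. By (6), $a$ commutes with itself and with the $J_i$, and
$$[a_\lambda b]=\hbar S,\qquad [L_\lambda a]=\hbar(\partial+\alpha\lambda)a+\tfrac12\hbar^3\lambda^3c .$$
The substitution $a\mapsto(\sum J_i^2)c$ embeds $W_\alpha$ in $\mathcal U/\hbar\mathcal U$ and respects the brackets. Hence $W_\alpha$ is a Poisson vertex algebra.

Modulo $\hbar^3$, the brackets of $L,J_i,a,b$ close. By the reordering argument of Lemma 10 below, the ordered monomials in these fields and their derivatives span a vertex subalgebra of $\mathcal U/\hbar^3\mathcal U$. These monomials are linearly independent modulo $\hbar$. So the subalgebra is a quantization modulo $\hbar^3$.

### 7.3. A filtration

Suppose that $\mathcal W$ is a chiral quantization modulo $\hbar^5$. Lift the six generators to $\mathcal W$, keeping their names, and fix an order on their derivatives. The ordered, normally ordered monomials form a basis of $\mathcal W$ over $A[\hbar]/\hbar^5$.

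Let $F^m$ be the $A$-span of the elements $\hbar^jM$, where $M$ is such a monomial of length $\ell$ and $j+\ell\ge m$.

**Lemma 10.** *We have $\partial F^m\subset F^m$, and $(F^m)_{(i)}F^{m'}\subset F^{m+m'}$ for all $i\in\mathbb Z$.*

*Proof.* Let $\tilde F^m$ be the $A$-span of all words $\hbar^ju^1_{(i_1)}\cdots u^\ell_{(i_\ell)}1$ with $j+\ell\ge m$. Here the $u^s$ are generators and the $i_s$ are arbitrary integers. The filtration $\tilde F$ has both stated properties, by the formula for the modes of a product. Clearly $F^m\subset\tilde F^m$.

The classical brackets of generators have no constant term. So $u_{(i)}u'\in\hbar F^1$ for generators $u,u'$ and $i\ge0$. By the commutator formula, exchanging two adjacent modes changes a word by an element of $\hbar^{j+1}\tilde F^{\ell-1}$. Such exchanges turn any word into zero or into a multiple of an ordered monomial of the same length. Descending induction on $j$ gives $\tilde F^m\subset F^m$. ∎

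It follows that changing the lifts by elements of $\hbar A$ does not change $F$. All congruences below are taken coefficientwise in $\lambda$ and $\mu$.

### 7.4. Central terms

Let $[u_\lambda u']_0$ be the linear part of the classical bracket, so that $[a_\lambda b]_0=0$. For generators $u,u'$,
$$[u_\lambda u']\equiv\hbar[u_\lambda u']_0+\hbar^2\kappa_\lambda(u,u')\pmod{F^3},\qquad\kappa_\lambda(u,u')\in A[\lambda].$$
Extend $\kappa$ by sesquilinearity. The Jacobi identity modulo $F^4$ gives
$$\kappa_\lambda(u,[u'{}_\mu u'']_0)-\kappa_\mu(u',[u_\lambda u'']_0)=\kappa_{\lambda+\mu}([u_\lambda u']_0,u'').\tag{7}$$

*Currents.* Take all three arguments of (7) in $\mathfrak s$. At $\lambda=\mu=0$, it says that $y\mapsto\kappa_0(y,\cdot)$ is a 1-cocycle with values in $\mathfrak s^*\otimes A$. By Whitehead's lemma, $\kappa_0(y,y')=\eta([y,y'])$ for a linear map $\eta:\mathfrak s\to A$. Replacing $y$ by $y+\hbar\eta(y)$ makes $\kappa_0$ vanish on $\mathfrak s$.

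Now (7) at $\lambda=0$ says that $\kappa_\mu$ is invariant, hence a multiple of $(\cdot|\cdot)$. In general, (7) says that this multiple is additive in $\mu$. So $\kappa_\lambda(y,y')=k\lambda(y|y')$ with $k\in A$. Skew-symmetry gives $\partial k=0$, so $k\in\mathbb C$. Finally, (7) for $(L,y,y')$ gives $\kappa_\lambda(L,[y,y'])=0$, so $\kappa(L,\mathfrak s)=0$.

*The pairs $(L,a)$ and $(L,b)$.* Let $u\in\{a,b\}$ have weight $\Delta\notin\mathbb Z$, and put $N(\lambda)=\kappa_\lambda(L,u)$. Replacing $u$ by $u+\hbar f$, with $f\in A$, changes $N$ by $-(\partial+\Delta\lambda)f$. So we may assume that $N$ has no linear term in $\lambda$. For $(L,L,u)$, equation (7) reads
$$(\lambda+\partial+\Delta\mu)N(\lambda)-(\mu+\partial+\Delta\lambda)N(\mu)=(\lambda-\mu)N(\lambda+\mu).$$
The coefficient of $\lambda^1\mu^0$ gives $N(0)=0$. The coefficient of $\mu^1$ then gives $(\Delta+1)N=\lambda\,dN/d\lambda$. Since $\Delta\notin\mathbb Z$, this forces $N=0$.

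*The other pairs containing $a$ or $b$.* Let $u$ be as above, and let $u'\in\{a,b\}\cup\mathfrak s$ have weight $\Delta'$. Put $N(\lambda)=\kappa_\lambda(u,u')$. For $(L,u,u')$, equation (7) reads
$$(\mu+\partial+\Delta'\lambda)N(\mu)+((\Delta-1)\lambda-\mu)N(\lambda+\mu)=0 .$$
Setting $\lambda=0$ gives $\partial N=0$. Setting $\mu=0$ then shows that $N\in\mathbb C$ and $(\Delta+\Delta'-1)N=0$. If $u'\ne u$, the factor is $\Delta$ or $2$, so $N=0$. If $u'=u$, skew-symmetry gives $N=0$.

We have arranged that $\kappa$ vanishes, apart from the level $k$ and possibly $\kappa(L,L)$. Define $S$ using these lifts. Then (5) holds modulo $F^3$. By Lemma 10 and the Wick formula, (6) holds modulo $F^4$, and $[a_\lambda S]\in F^4$.

### 7.5. The contradiction

Let $E=E_L\oplus E_{\mathfrak s}\oplus E_a\oplus E_b$ be the $A$-span of the generators and their derivatives. Modulo $F^4$,
$$[a_\mu b]\equiv\hbar S+\hbar^2\psi(\mu)+\hbar^3\chi(\mu),\qquad \psi\in E[\mu],\quad\chi\in A[\mu].$$
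Every other bracket of generators, apart from $[b_\mu a]$, differs from its value in §7.4 by an element of $\hbar^2E+\hbar^3A+F^4$. Also, by §7.4,
$$[a_\lambda E]\subset\hbar E_a+F^3,\qquad [E_\lambda b]\subset\hbar E_b+F^3.\tag{8}$$

We apply the Jacobi identity
$$[u_\lambda[a_\mu b]]=[[u_\lambda a]_{\lambda+\mu}b]+[a_\mu[u_\lambda b]]\tag{9}$$
modulo $F^5$, for three choices of $u$. The four summands of $\hbar^3E$ and the space $\hbar^4A$ are independent modulo $F^5$, so we may compare these components separately.

**Step 1: $\psi$ has no $L$-component.** Write that component as $P(\mu,\partial)L$, with the coefficients from $A$ on the left. We have $[a_\lambda L]\equiv\hbar((\alpha-1)\partial+\alpha\lambda)a$ modulo $F^3$.

Take $u=a$ in (9). By (8), the component in $\hbar^3E_a$ is the identity of commutative polynomials
$$P(\mu,\lambda+\partial)\bigl((\alpha-1)\partial+\alpha\lambda\bigr)=P(\lambda,\mu+\partial)\bigl((\alpha-1)\partial+\alpha\mu\bigr).$$
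Put $t=\lambda+\mu+\partial$ and $Q(\mu,t)=P(\mu,t-\mu)$. The identity becomes
$$Q(\mu,t)\bigl(\lambda+(\alpha-1)(t-\mu)\bigr)=Q(\lambda,t)\bigl(\mu+(\alpha-1)(t-\lambda)\bigr).$$
Substitute $\lambda=t+\mu/(\alpha-1)$. The right side vanishes. The linear factor on the left has $t$-coefficient $\alpha\ne0$. Hence $Q=0$, and so $P=0$.

**Step 2: $k=1$.** Write the $\mathfrak s$-component of $\psi$ as $M(\mu,\partial)\in\mathfrak s\otimes A[\mu,\partial]$. Take $u=y\in\mathfrak s$ in (9). By (8), the right side lies in $\hbar^3(E_a+E_b)+F^5$. By (6), the component in $\hbar^3E_{\mathfrak s}$ is
$$2(k-1)\lambda y+[y,M(\mu,\lambda+\partial)]=0 .$$
Take $y=J_1$ and pair with $J_1$. Since $(J_1|[J_1,M])=0$, we obtain $k=1$.

**Step 3: $k=0$.** Take $u=L$ in (9). By Step 1 and §7.4, $[L_\lambda\psi]\in\hbar E+F^3$. So, modulo $\hbar^3E+F^5$, the left side is
$$\hbar^2(\partial+2\lambda)S+\tfrac12k\hbar^4\lambda^3 .$$
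By (8), the right side, modulo the same subspace, is
$$\hbar\bigl((\alpha-1)\lambda-\mu\bigr)[a_{\lambda+\mu}b]+\hbar(\mu+\partial+\beta\lambda)[a_\mu b].$$
The terms containing $S$ cancel, because $\alpha+\beta=3$. The component in $\hbar^4A$ is
$$\tfrac12k\lambda^3=\bigl((\alpha-1)\lambda-\mu\bigr)\chi(\lambda+\mu)+(\mu+\partial+\beta\lambda)\chi(\mu).$$
Setting $\lambda=0$ gives $\partial\chi=0$. Let $\chi_2$ be the coefficient of $\mu^2$ in $\chi(\mu)$. The terms of total degree three give
$$\tfrac12k\lambda^3=\chi_2\bigl((\alpha-1)\lambda^3+(2\alpha-3)\lambda^2\mu\bigr).$$
Since $\alpha\ne3/2$, we get $\chi_2=0$, and hence $k=0$. This contradicts Step 2. ∎

## 8. Proof of Corollary 3

The $\mathbb C[\partial]$-module $W_\alpha/\mathbb C$ is free. So the quantization of §7.2 can be written on $W_\alpha\otimes\mathbb C[\hbar]/\hbar^3$ with undeformed unit and translation operator. Its reduction modulo $\hbar^2$ is a first-order deformation of the commutative algebra $W_\alpha$. This deformation extends modulo $\hbar^3$. By Theorem 2 it does not extend modulo $\hbar^5$, with or without translation invariance.

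This cannot happen in a graded Lie algebra with zero differential. There, if $\hbar\xi$ extends to a Maurer–Cartan element modulo $\hbar^3$, then $[\xi,\xi]=0$. So $\hbar\xi$ is itself a Maurer–Cartan element to all orders.

Coisson brackets are the Maurer–Cartan elements of $\mathfrak p$, which has zero differential. This proves the first assertion. Quasi-isomorphic dg Lie algebras have isomorphic deformation functors [Ko, §4.4], which proves the second. ∎

**Scope.** The bracket in Theorem 2 involves derivatives. These results do not decide whether the arc algebra of every polynomial Poisson structure on affine space can be quantized.
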